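# How Many Periods Is a Cross Section Worth? Estimating the Law of Aggregate Shocks from Short Panels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The law of an aggregate shock is usually thought to be estimable only at rate $T^{-1/2}$, however many units $N$ a panel contains. We derive the efficiency bound when the first cross section is treated as data, and find that $N$ can substitute for $T$. For finite-state panels satisfying a bound on persistence, and for almost all micro transition matrices, the panel is worth $T+\kappa\log N$ periods of aggregate data. The constant $\kappa$ is explicit in the entropy of the shocks and the Lyapunov exponents of the micro dynamics. If the entropy is below the total contraction rate, a single cross section consistently estimates the law of the shocks. If it is above, no panel of fixed length does. We construct an estimator that attains the bound. For Gaussian shocks and heterogeneous autoregressive units, we obtain a logarithmic gain at every frequency, with a weight given by an equilibrium measure.

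## 1. Introduction

Many quantities of economic interest depend on the law of aggregate shocks. Examples are the frequency of recessions and the long-run unemployment rate. The micro data used to study them usually cover many units and few periods. Averaging over units removes idiosyncratic risk but leaves the realized aggregate path, so cross-sectional averages converge to conditional expectations (Chamberlain, 1984; Andrews, 2005).

The accepted conclusion is that only time is informative about this law. Gagliardini and Gouriéroux (2014) derive an efficiency bound of order $T^{-1/2}$ for macro parameters. Hahn, Kuersteiner and Mazzocco (2020, 2022) add a long time series to the micro data, on the ground that a cross section has no information about the aggregate process. Yet the first cross section of a dynamic panel was itself produced by all earlier shocks. To our knowledge, its contribution to the efficiency bound has not been determined. We determine it in two standard classes of models.

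Our first result identifies how much of the past a cross section reveals. Let units follow finite-state Markov chains whose transition matrices depend on a finite-state aggregate process with entropy rate $h$. Let $\chi_1\le\dots\le\chi_d$ be the rates at which the cross-sectional distribution forgets its initial value. Add these rates in order until their sum exceeds $h$, and call the last one added $\chi_{J+1}$. To first order, the latest $\log N/(2\chi_{J+1})$ aggregate states can be recovered, and no longer stretch can.

Our second result shows that the recovered states exhaust the local information in the cross section. This is not automatic, because older shocks can still move the distribution by much more than its sampling error. We show that their effects overlap so heavily that they add nothing to first order. If $h$ exceeds the sum of all the rates, consistent estimation with fixed $T$ is impossible.

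Third, we show that the gain does not depend on discrete shocks. It also arises with Gaussian shocks when units differ in persistence. Table 1 collects the results.

**Table 1. Effective number of aggregate observations, to first order**

| Aggregate shocks | Transitions only | Whole panel |
|---|---|---|
| Finite-state, $h<\chi_1+\dots+\chi_d$ | $T$ | $T+\log N/(2\chi_{J+1})$ |
| Finite-state, $h>\chi_1+\dots+\chi_d$ | $T$ | $T$ |
| Gaussian, at frequency $\omega$ | $T$ | $T+w(\omega)\log N/(2\chi)$ |

*The first two rows hold for almost all micro transition matrices under Assumptions 1 and 2. Section 4 defines $w$ and $\chi$.*

Three lines of earlier work are relevant. The first is the econometrics of common shocks cited above. Its theorems do not conflict with ours, since they do not use the dependence of the first cross section on the infinite past. Ng and Gospodinov (2026) study a different way in which time-series properties enter a cross section, through regressions on time-averaged data.

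The second is the geometry of self-affine measures, of which the law of the cross-sectional distribution is an example. We use the transversality method of Falconer (1988) and Solomyak (1998), and a Fourier second-moment argument in the manner of Peres and Schlag (2000). The closest result is due to Jordan, Pollicott and Simon (2007). They show that such measures typically have the dimension proposed by Kaplan and Yorke (1979), and a density when entropy exceeds total contraction. The entropy threshold therefore comes from that literature, and $J$ is the integer part of that dimension. The recovery horizon, the likelihood expansion and the efficient estimator are our contributions. Reading symbols from one noisy real number is also the principle of analog codes (Chen and Wornell, 1998). Our use of a weight that is free of the unknown law follows universal decoding (Csiszár and Körner, 1981).

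The third is approximation theory. In the Gaussian model, geometric decay of the relevant eigenvalues goes back to Widom (1966) and Fisher and Micchelli (1980). Toeplitz approximations in rational bases appear in Ninness, Hjalmarsson and Gustafsson (1999). We prove the versions we need.

*Outline.* Section 2 gives an example. Sections 3 and 4 treat finite-state and Gaussian shocks, and Section 5 draws conclusions. The appendices contain all proofs.

## 2. A binary example

Let the recession indicator $Z_t$ be iid Bernoulli$(\theta)$. An employed worker becomes unemployed with probability $b_{Z_t}$, and an unemployed worker stays unemployed with probability $b_{Z_t}+\lambda$. Suppose that $b_0\ne b_1$ and $0<\lambda<1/2$ are known. The population unemployment rate satisfies $x_t=\lambda x_{t-1}+b_{Z_t}$, so
$$
x_0=\frac{b_0}{1-\lambda}+(b_1-b_0)\sum_{j\ge0}\lambda^jZ_{-j}.
$$

A survey of $N$ workers at date $0$ measures $x_0$ with error of order $N^{-1/2}$. The sample rate is inconsistent for the long-run rate $\mathbb Ex_0$. However, two histories that first differ at lag $j$ give values of $x_0$ that are at least
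$$
|b_1-b_0|\,\lambda^j\,\frac{1-2\lambda}{1-\lambda}
$$
apart. The survey therefore reveals about $\log N/\{2\log(1/\lambda)\}$ past shocks. Their average is consistent for $\theta$, and hence yields a consistent estimator of $\mathbb Ex_0$.

In this example histories never overlap and there is one contraction rate. Both features disappear when there are more aggregate or individual states.

## 3. Finite-state shocks

### 3.1 The model

Let $(Z_t)_{t\in\mathbb Z}$ be a stationary Markov chain on a finite set $\mathcal Z$ with at least two elements. Its transition probabilities are positive. The unknown parameter $\theta\in\Theta$ lists the off-diagonal ones. Write $h$ for the entropy rate and $\mathcal I$ for the Fisher information per transition.

Fix $k\ge1$ and call $S_t=(Z_t,\dots,Z_{t-k+1})$ the aggregate state. Given the aggregate path, the units are independent Markov chains on $\{0,\dots,d\}$, started in the infinite past, with
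$$
\Pr(y_{it}=j\mid y_{i,t-1}=y,\ Z)=P_{S_t}(y,j).
$$
We observe $y_{it}$ for $1\le i\le N$ and $0\le t\le T$. The case $T=0$ is a single cross section. The matrices $P=(P_a)_{a\in\mathcal Z^k}$ are known for now.

Let $x_t\in\mathbb R^d$ contain the conditional probabilities of states $1,\dots,d$. It lies in the simplex $\mathcal X=\{x\ge0:\sum_jx_j\le1\}$ and satisfies
$$
x_t=f_{S_t}(x_{t-1}),\qquad f_a(x)=A_ax+b_a,\tag{1}
$$
where $b_a(j)=P_a(0,j)$ and $A_a(j,y)=P_a(y,j)-P_a(0,j)$. We measure persistence by
$$
\lambda=\max_{a,y,y'}\ \tfrac12\sum_{j=0}^d|P_a(y,j)-P_a(y',j)|,
$$
which depends only on $A=(A_a)$.

**Assumption 1.** The matrices $P_a$ are distinct and nonsingular, with positive entries. Either $\lambda<1/2$ or $\lambda+2\lambda^{\lceil k/2\rceil}<1$.

Let $\sigma_1\ge\dots\ge\sigma_d$ denote singular values. By Furstenberg and Kesten (1960), applied to exterior powers, the limits
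$$
\chi_j=-\lim_{n\to\infty}\frac1n\log\sigma_j(A_{S_0}A_{S_{-1}}\cdots A_{S_{1-n}})
$$
exist almost surely and are constant. They satisfy $\log(1/\lambda)\le\chi_1\le\dots\le\chi_d<\infty$. Put $\Lambda_0=0$ and $\Lambda_j=\chi_1+\dots+\chi_j$.

**Assumption 2.** $h\notin\{\Lambda_1,\dots,\Lambda_d\}$.

Define
$$
J=\max\{j:\Lambda_j<h\},\qquad
\kappa=\begin{cases}1/(2\chi_{J+1}),&J<d,\\ 0,&J=d.\end{cases}\tag{2}
$$

Below, "for almost every $P$" means for every $A$ and Lebesgue-almost every $b=(b_a)$ such that Assumption 1 holds. The exceptional set does not depend on $\theta$. Limits are taken as $N\to\infty$, and $T$ may depend on $N$.

### 3.2 Recovering the aggregate history

A *history* is a possible value $s=(s_1,s_2,\dots)$ of $(S_0,S_{-1},\dots)$. A *word* $w=(w_1,\dots,w_n)$ is an initial segment of a history, and $w|i$ denotes its first $i$ entries. Put
$$
A_w=A_{w_1}\cdots A_{w_n},\qquad f_w=f_{w_1}\circ\dots\circ f_{w_n},
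$$
with the identity for the empty word. Let $p_\theta(w)$ be the probability that the history begins with $w$. Let $q(w)$ be the average of $p_\vartheta(w)$ under the uniform distribution of $\vartheta$ on $\Theta$.

Set $\ell=\lfloor\frac12\log N-\log\log N\rfloor$ and $\varepsilon=e^{-\ell}$. For a word of length $n$ and $0\le i<n$, define
$$
\tau_l(w)=\max\{\sigma_l(A_w),\varepsilon\},\qquad
R_i(w)=\min_{1\le j\le d}\ \prod_{l=1}^j\frac{\tau_l(w)}{\tau_l(w|i)}.
$$
The ratio $R_i(w)$ measures how easily $w$ could fit the data by accident if its first error were at position $i+1$.

Let $\hat x$ contain the sample frequencies at date $0$. Say that $w$ *fits* if $\operatorname{dist}(\hat x,f_w(\mathcal X))\le\varepsilon$. Say that it *certifies* its first $m\le n$ entries if
$$
R_i(w)\le e^{-\sqrt\ell}\,q(w_{i+1},\dots,w_n)\qquad\text{for all }0\le i<m.\tag{3}
$$
Among fitting words of length at most $\ell^2$, choose one that certifies the largest number $\hat m$ of entries, and report those entries. The rule does not use $\theta$, $h$ or the exponents.

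**Theorem 1 (The recoverable history).** For almost every $P$ and every $\theta$ satisfying Assumption 2, the following hold.

(a) With probability tending to one, the report equals $(S_0,\dots,S_{1-\hat m})$. Moreover $\hat m/\log N\to_p\kappa$, and $\hat m=O_p(1)$ if $\kappa=0$.

(b) Let $n_N\to\infty$, with $n_N\ge(1+\delta)\kappa\log N$ for some $\delta>0$. Every possibly randomized guess of $(S_0,\dots,S_{1-n_N})$ based on the panel and on $S_1,\dots,S_T$ is correct with probability tending to zero.

See Appendix A.3 for the proof.

### 3.3 Efficient estimation

For $1\le t\le T$, estimate $S_t$ by the index of the matrix $P_a$ nearest to the empirical transition matrix at date $t$. Join these states to the report of Section 3.2. Let $\hat\theta$ be the transition frequencies of $Z$ along the resulting path. Define it arbitrarily if the path is inadmissible or a denominator is zero. Write $\mathbb P_\theta^{N,T}$ for the law of the panel.

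**Theorem 2 (Efficiency bound).** For almost every $P$ and every $\theta$ satisfying Assumption 2, the following holds. Suppose that $\log(T+1)=o(N)$ and
$$
M=T+\kappa\log N\to\infty .
$$
Then $\sqrt M(\hat\theta-\theta)\to_d\mathcal N(0,\mathcal I^{-1})$. For every fixed vector $\eta$, under $\theta$,
$$
\log\frac{d\mathbb P^{N,T}_{\theta+\eta/\sqrt M}}{d\mathbb P^{N,T}_\theta}
=\eta'\mathcal I\sqrt M(\hat\theta-\theta)-\tfrac12\eta'\mathcal I\eta+o_p(1).\tag{4}
$$

The proof is in Appendix A.3. Expansion (4) is local asymptotic normality with the information of $M$ observed periods. By the convolution and local minimax theorems (van der Vaart, 1998, Chapter 8), $\mathcal I^{-1}/M$ is the efficiency bound, and $\hat\theta$ is regular and efficient. Since $(T+\hat m)/M\to_p1$, the usual Markov chain standard errors apply to the recovered path.

**Theorem 3 (Impossibility above the threshold).** For almost every $P$, every $\theta$ with $h>\Lambda_d$, and every fixed $T$,
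$$
\lim_{\vartheta\to\theta}\ \sup_N\ \big\|\mathbb P_\vartheta^{N,T}-\mathbb P_\theta^{N,T}\big\|_1=0 .
$$
Hence no estimator is consistent throughout a neighborhood of $\theta$.

This is also proved in Appendix A.3.

### 3.4 Scope

**Unknown micro dynamics.** The conclusions about $\hat m$ and $\hat\theta$ remain valid if $P$ is replaced by stochastic matrices $\hat P=P+O_p(N^{-1/2})$. These may be computed from the panel, from $S_1,\dots,S_T$, or from independent data. The proofs cover this case. For example, pooled transition frequencies qualify when the in-sample aggregate states are observed and $T\to\infty$, however slowly.

**The value of $\kappa$.** If $d\log(1/\lambda)>\log|\mathcal Z|$, then $\kappa>0$ for every $\theta$. The constant can jump as $\theta$ varies. Take three aggregate values, $k=1$, and $A_a=\operatorname{diag}(0.45,0.1)$ for all $a$. Then $\kappa\approx0.63$ when $h<\log(1/0.45)$, and $\kappa\approx0.22$ when $h>\log(1/0.45)$.

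**Exceptional matrices.** A null set must be excluded. If $k=2$ and $b_{S_t}=g(Z_t)-A_{S_t}g(Z_{t-1})$ for some function $g$, then $x_t=g(Z_t)$ and the past is erased. The employment process of Krusell and Smith (1998) is calibrated to have this property.

**Persistence and stationarity.** Assumption 1 permits every $\lambda<1$ when transitions depend on sufficiently many aggregate lags. With $k=1$ it requires $\lambda<1/2$. The gain also relies on the model having held before the sample began.

## 4. Gaussian shocks

Consider heterogeneous autoregressions of the type studied by Robinson (1978) and Granger (1980):
$$
y_{it}=\rho_iy_{i,t-1}+Z_t+u_{it}.\tag{5}
$$
We observe the stationary solution for $0\le t\le T$, together with the $\rho_i$. One may think of $\rho_i$ as a known function of an observed characteristic.

**Assumption 3.** The families $(\rho_i)$, $(u_{it})$ and $(Z_t)$ are independent. The $u_{it}$ are iid standard normal. The $\rho_i$ are iid on an interval $E=[\underline\rho,\bar\rho]\subset(-1,1)$, with a density that is bounded away from zero on $E$ and free of $\theta$. The process $Z$ is centered, stationary and Gaussian, with
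$$
\mathbb EZ_tZ_0=\frac1{2\pi}\int_{-\pi}^{\pi}e^{\mathrm it\omega}f_\theta(\omega)\,d\omega .
$$
The parameter ranges over an open subset of a Euclidean space. The function $f_\theta$ is positive, and $f_\theta$ and $\nabla_\theta f_\theta$ are continuous in $(\theta,\omega)$.

Let $g(x,y)=\log|(1-xy)/(x-y)|$. We use the following fact from potential theory (Saff and Totik, 1997, Section II.5). A unique probability measure $\mu$ on $E$ minimizes $\iint g\,d\mu\,d\mu$. If $\chi\in(0,\infty)$ is the minimum, then
$$
\int g(x,y)\,d\mu(y)=\chi\qquad\text{for all }x\in E.\tag{6}
$$
Define
$$
w(\omega)=\int_E\frac{1-x^2}{|1-xe^{\mathrm i\omega}|^2}\,d\mu(x).
$$
This weight is positive and has average one over frequencies.

**Theorem 4 (Information with Gaussian shocks).** Let Assumption 3 hold, let $T\ge0$ be arbitrary, and put $M=T+\log N/(2\chi)$. The Fisher information of the panel, given the $\rho_i$, is
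$$
\mathcal I_{N,T}=\frac1{4\pi}\int_{-\pi}^{\pi}\nabla\log f_\theta\,\nabla\log f_\theta'\,
\Big\{T+w(\omega)\frac{\log N}{2\chi}\Big\}\,d\omega+o_p(M).\tag{7}
$$
If $\mathcal I_{N,T}/M\to_p\mathcal I_\infty$, the model is locally asymptotically normal at rate $M^{-1/2}$, with information $\mathcal I_\infty$.

Appendix B contains the proof. The term in $T$ is Whittle's information for an observed series. The cross section adds $\log N/(2\chi)$ periods, distributed unevenly across frequencies. No exceptional set is needed, and $E$ may be any nondegenerate closed interval in $(-1,1)$.

## 5. Conclusion

We draw three conclusions.

1. A cross section can consistently estimate the law of aggregate shocks. Its precision grows as $\sqrt{\log N}$.
2. In the finite-state model, the comparison of entropy with total contraction decides whether this happens. The exponent at which cumulative contraction overtakes entropy gives the exact constant.
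3. With Gaussian shocks, heterogeneous persistence produces a gain of the same order.

We have not resolved the boundary cases $h=\Lambda_j$, or finite-state models that violate the persistence bound in Assumption 1.

## Appendix A. Finite-state results

### A.1 Notation

Fix $A$. Let $\psi\ge0$ be a smooth, compactly supported function of $b$ that is at least one wherever $(A,b)$ defines stochastic matrices. Constants $c,C$ may change between lines. They never depend on $N$, $T$, words or histories.

In the norm $|x|_*=|\sum_jx_j|+\sum_j|x_j|$, each $A_a$ has operator norm at most $\lambda$. In the Euclidean norm, therefore, $\|A_w\|\le C\lambda^{|w|}$, where $|w|$ is the length of $w$. Put
$$
\Gamma=\log\max_a\|A_a^{-1}\|,\qquad \alpha=\frac1{(d+2)\Gamma},\qquad\beta=\frac2{\log(1/\lambda)} .
$$
Since $\Gamma\ge\log(1/\lambda)$, we have $0<\alpha<\beta$.

Iterating (1) gives $x_0=\pi(s)$, where
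$$
\pi(s)=\sum_{j\ge0}A_{s|j}\,b_{s_{j+1}}
$$
is linear in $b$. For each word $w$, fix a history $w^*$ that begins with $w$.

Integrating over a ball of radius $c/|w|$ around $\theta$ gives, for nonempty $w$,
$$
p_\theta(w)\le C_\theta|w|^{\dim\Theta}q(w).\tag{A.1}
$$
By the ergodic theorem and the definition of the exponents, almost surely under $\theta$ and uniformly in $i\le n$,
$$
\log p_\theta(s|i)=-ih+o(n),\qquad\log\sigma_l(A_{s|i})=-i\chi_l+o(n).\tag{A.2}
$$

**Volumes.** For the lower bounds we allow any $\ell\in\mathbb N\cup\{\infty\}$, with $\varepsilon=e^{-\ell}$. Define $V(w)=\prod_{l\le d}\tau_l(w)$ and
$$
G^\vartheta_{n,i}=\frac{p_\vartheta(s|n+i)}{p_\vartheta(s|n)}\cdot\frac{V(s|n)}{V(s|n+i)} .
$$
Suppose $\kappa>0$, $\ell\to\infty$ and $\vartheta\to\theta$. Almost surely under $\theta$, uniformly over $\ell/\chi_{J+1}\le n\le C\ell$ and $0\le i\le C\ell$,
$$
\log G^\vartheta_{n,i}\le-i(h-\Lambda_J)+o(\ell).\tag{A.3}
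$$
Indeed, by (A.2), a factor $l\le J$ contributes at most $i\chi_l+o(\ell)$ to the log volume ratio. A factor $l>J$ contributes at most $o(\ell)$, because $\tau_l(s|n)\le\varepsilon e^{o(\ell)}$.

**Smoothing.** Let $\xi,\xi'$ be independent of each other and of everything else, with a smooth density $\phi$ supported in the unit ball. For $n\ge1$ and $r\in\mathbb N\cup\{\infty\}$, put
$$
X_r=\pi(s)+e^{-r}A_{s|n}\xi+\varepsilon\xi' .
$$
Let $\nu_r^\vartheta$ be the law of $(s|n,X_r)$ under $\vartheta$.

We will use two elementary facts. First, let $m\ge n+\beta r$. Replacing $\pi(s)$ by $\pi((s|m)^*)$ in $X_r$ amounts to shifting $\xi$ by at most $Ce^r\lambda^{m-n}\le Ce^{-r}$. This changes the conditional law of $X_r$ given $s$ by at most $Ce^{-r}$ in $L^1$. We call this operation *truncation at $m$*.

Second, for any invertible matrix $B$, a change of variables in its singular basis gives
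$$
\int_{\mathbb R^d}(1+|B'\zeta|)^{-d-1}(1+\varepsilon|\zeta|)^{-d-1}d\zeta\le\frac C{\prod_l\max\{\sigma_l(B),\varepsilon\}}.\tag{A.4}
$$
By Fourier inversion, the right side also bounds the density of $B\xi+\varepsilon\xi'$.

The *simulated panel* draws its $N$ initial states independently from the point of $\mathcal X$ nearest to $X_r$. It then applies $P_{S_1},\dots,P_{S_T}$. Its *error* is the $L^1$ distance between the law of $(s|n,S_1,\dots,S_T,\text{panel})$ and the corresponding law with the simulated panel.

### A.2 Lemmas

These lemmas are proved in Appendix A.4.

**Lemma A.1 (Transversality).** If distinct histories $s,s'$ have longest common prefix $v$, then $\pi(s)-\pi(s')=A_vDb$. Here $D$ is a linear map that does not depend on $b$ and satisfies $c|\zeta|\le|D'\zeta|\le C|\zeta|$.

**Lemma A.2 (Recovery).** For almost every $P$ and every $\theta$, the report of Section 3.2 is correct with probability tending to one. If Assumption 2 holds, then $\Pr\{\hat m\ge(1-\delta)\kappa\log N\}\to1$ for every $\delta>0$. Both claims also hold with $\hat P$ in place of $P$.

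**Lemma A.3 (Smoothing).** For almost every $P$ and every $\gamma>0$, the following holds for all large $r$. Suppose that $1\le n\le r^2$, $r<r'\le r^2$ and $\ell\in\{1,\dots,r^2\}\cup\{\infty\}$. Suppose also that all transition probabilities under $\vartheta$ are at least $1/r$. Then
$$
\|\nu_r^\vartheta-\nu_{r'}^\vartheta\|_1\le2\Pr\nolimits_\vartheta(\mathcal E)+r^{-2},
$$
where $\mathcal E$ is the event that $G^\vartheta_{n,i}>e^{-\gamma r}$ for some $i$ with $\alpha r\le i\le\lceil\beta r'\rceil$.

**Lemma A.4 (Simulation).** For almost every $P$ and every $\theta$ satisfying Assumption 2, the following hold.

(a) Let $\kappa>0$ and $\ell=\lceil\frac12\log N+\log\log N\rceil$. Let $\ell/\chi_{J+1}\le n=O(\ell)$ and $r=\lceil\delta\ell\rceil$, with $\delta\in(0,1)$ fixed. The error tends to zero under any sequence $\vartheta=\theta+O(\ell^{-1/2})$.

(b) Let $\kappa=0$ and $\ell=\infty$. The error is at most $C/r$ for all $N,T$, all $1\le n\le r^2$, and all $\vartheta$ in a neighborhood of $\theta$.

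Both statements remain true after truncation at $m=n+\lceil\beta r\rceil$.

### A.3 Proofs of Theorems 1–3

**Proof of Theorem 1.** Part (a) follows from Lemma A.2 and part (b), applied to the report itself.

For (b), first consider a guess of $s|n$ from the simulated panel. Take $1\le n_0<n$, and reveal both $u=s|n_0$ and $X_r$ to the guesser. Given these, the future states and the simulated panel are only additional randomization.

Given $u$, the vector $X_r$ lies in a set of volume at most $CV(u)$. Given $s|n=w$, its density is at most $Ce^{dr}/V(w)$, by (A.4). For any $t>0$, consider the words with $p_\theta(w)V(u)/\{p_\theta(u)V(w)\}\le t$. For each of them, the joint density of $(w,X_r)$ given $u$ is at most $Ce^{dr}t/V(u)$. Only one word can be guessed at each value of $X_r$, so
$$
\Pr(\text{correct guess})\le\Pr(G^\theta_{n_0,n-n_0}>t)+Ce^{dr}t .\tag{A.5}
$$
Choose $t=\exp\{-(n-n_0)(h-\Lambda_J)/2\}$.

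If $\kappa>0$, take $\ell$ as in Lemma A.4(a), $n_0=\lceil\ell/\chi_{J+1}\rceil$ and $n=\lceil(1+\delta/2)\ell/\chi_{J+1}\rceil$. Then $n\le n_N$ for large $N$. The first term in (A.5) vanishes by (A.3). The second vanishes for $r=\lceil\delta'\ell\rceil$ with $\delta'$ small enough.

If $\kappa=0$, take $\ell=\infty$, $n_0=1$, $n=n_N$ and $r=\lceil\sqrt n\rceil$. Both terms vanish, the first by (A.2).

In either case, Lemma A.4 transfers the conclusion to the actual panel. ∎

**Proof of Theorem 2.** All individual states have conditional probabilities bounded away from zero, and the $P_a$ are distinct. By Hoeffding's inequality, the probability of misclassifying any of $S_1,\dots,S_T$ is at most $CTe^{-cN}+o(1)$, which tends to zero.

Let $\vartheta=\theta+\eta/\sqrt M$. Let $\mathcal L_m$ be the likelihood ratio of $\vartheta$ to $\theta$ for $(S_t:-m<t\le T)$, and let $\mathcal L$ be the likelihood ratio for the panel. Factor $\mathcal L_m$ backward in time. Each factor has conditional mean one and conditional second moment at most $1+C/M$. Hence, for $m\le m'=O(M)$,
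$$
\mathbb E\mathcal L_m^2\le C,\qquad\mathbb E(\mathcal L_{m'}-\mathcal L_m)^2\le C(m'-m+k)/M.\tag{A.6}
$$
Put $m_0=\lfloor\kappa\log N\rfloor$. We claim that
$$
\mathbb E|\mathcal L-\mathcal L_{m_0}|\to0.\tag{A.7}
$$

Fix $\delta\in(0,1)$ and $R>1$. Put $m_-=\lfloor(1-\delta)\kappa\log N\rfloor$ and $F=\min\{\mathcal L_{m_-},R\}$. If $\kappa>0$, use Lemma A.4(a) with $n=\lceil\ell/\chi_{J+1}\rceil$. If $\kappa=0$, use Lemma A.4(b) with $n=1$ and $r=\lceil1/\delta\rceil$. Truncate at $m=n+\lceil\beta r\rceil$. In both cases $m_-\le m_0\le n$ and $m-m_-\le C\delta M+o(M)$. By (A.6),
$$
\mathbb E|\mathcal L_m-F|+\mathbb E|\mathcal L_{m_0}-F|\le C(\sqrt\delta+R^{-1})+o(1).\tag{A.8}
$$

The truncated simulation is a Markov kernel from $(S_t:-m<t\le T)$. It is the same under $\theta$ and $\vartheta$, and it retains the arguments of $F$. Its joint laws $\tilde{\mathbb P}$ therefore satisfy
$$
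\|\tilde{\mathbb P}_\vartheta-F\,\tilde{\mathbb P}_\theta\|_1\le\mathbb E|\mathcal L_m-F|.
$$
Passing to the actual joint laws costs at most $(1+R)\{C\delta+o(1)\}$.

By Lemma A.2 and the first paragraph, some function $\hat F\in[0,R]$ of the panel equals $F$ with $\theta$-probability tending to one. Substitute $\hat F$ for $F$ and take the marginal law of the panel. This bounds $\mathbb E|\mathcal L-\hat F|$. Together with (A.8), it gives
$$
\limsup\mathbb E|\mathcal L-\mathcal L_{m_0}|\le C(\sqrt\delta+R^{-1}+R\delta).
$$
Letting $\delta\to0$ and then $R\to\infty$ proves (A.7).

Let $\tilde\theta$ be the transition frequencies computed from the true states $(S_t:-m_0<t\le T)$. For an observed positive Markov chain, $\sqrt M(\tilde\theta-\theta)\to_d\mathcal N(0,\mathcal I^{-1})$, and $\log\mathcal L_{m_0}$ has expansion (4) with $\tilde\theta$ in place of $\hat\theta$ (Billingsley, 1961). In particular $\log\mathcal L_{m_0}=O_p(1)$, so (A.7) gives the same expansion for $\log\mathcal L$.

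Finally, Theorem 1 gives $\hat m-m_0=o_p(M)$. Apply Doob's maximal inequality to the martingales formed by the centered transition counts. It shows that adding or deleting these $o_p(M)$ periods changes the frequencies by $o_p(M^{-1/2})$. Thus $\hat\theta-\tilde\theta=o_p(M^{-1/2})$. ∎

**Proof of Theorem 3.** Apply Lemma A.4(b) with $n=1$ and truncation. The simulated panel depends on only $T+m$ aggregate states. For $\vartheta$ near $\theta$, therefore,
$$
\sup_N\|\mathbb P^{N,T}_\vartheta-\mathbb P^{N,T}_\theta\|_1\le C/r+C(T+m+k)|\vartheta-\theta|.
$$
Let $\vartheta\to\theta$ and then $r\to\infty$. An estimator that is consistent at two distinct parameters would force their distance to tend to $2$ as $N\to\infty$. ∎

### A.4 Proofs of the lemmas

**Proof of Lemma A.1.** After removing the common prefix, we may assume $s_1\ne s_1'$. The coefficient of $b_a$ in $\pi(s)-\pi(s')$ is
$$
D_a=\sum_{j\ge0}\big(A_{s|j}1\{s_{j+1}=a\}-A_{s'|j}1\{s'_{j+1}=a\}\big).
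$$
The upper bound is immediate. For the lower bound, it suffices to find a uniformly bounded right inverse of $D$. For $a\in\mathcal Z^k$, let $a^+$ and $a^-$ denote its first and last $k-1$ coordinates. Every history satisfies $s_j^-=s_{j+1}^+$.

*Case 1: $s_1^+\ne(s_1')^+$.* Given $y\in\mathbb R^d$, set
$$
b_a=y\,1\{a^+=s_1^+\}-A_ay\,1\{a^-=s_1^+\}.
$$
The series telescope, giving $\pi(s)=y$ and $\pi(s')=0$.

*Case 2: $\lambda<1/2$.* This is Solomyak's argument. Each term with $j\ge1$ enters at most one of $D_{s_1}$ and $D_{s_1'}$. Hence
$$
\|D_{s_1}-I\|_*+\|D_{s_1'}+I\|_*\le2\lambda/(1-\lambda).
$$
One of the two norms is at most $\lambda/(1-\lambda)<1$, and the corresponding block has a bounded inverse.

*Case 3: $s_1^+=(s_1')^+$ and $\lambda+2\lambda^{k'}<1$, where $k'=\lceil k/2\rceil$.* The strings $a=s_1$ and $a'=s_1'$ differ only in their last coordinate. Say that $a$ has period $j$ if $a_i=a_{i+j}$ for all $i\le k-j$. Suppose $a$ and $a'$ had periods $j,j'<k'$. Then $j+j'\le k-1$, and
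$$
a_k=a_{k-j}=a'_{k-j}=a'_{k-j-j'}=a_{k-j-j'}=a_{k-j'}=a'_{k-j'}=a'_k,
$$
a contradiction.

So one of them, say $a$, has no period below $k'$. Its occurrences in any history are then at least $k'$ apart. Summing separately over $s$ and $s'$ gives
$$
\|D_a-I\|_*\le\frac{\lambda^{k'}}{1-\lambda^{k'}}+\frac\lambda{1-\lambda^{k'}}<1 .
$$
Again $D_a$ has a bounded inverse. ∎

**Proof of Lemma A.2.** *Step 1: one false word.* Fix a history $s$ and a word $w$ that first disagrees with $s$ at position $i+1$. We show that
$$
\int1\{\operatorname{dist}(\pi(s),f_w(\mathcal X))\le3\varepsilon\}\,\psi(b)\,db\le CR_i(w).\tag{A.9}
$$
On this event, $\pi(s)-\pi(w^*)=A_{w|i}Db$ lies in an ellipsoid with semiaxes $C\tau_l(w)$ that does not depend on $b$. Every $j$-dimensional orthogonal projection of the ellipsoid has volume at most $C\prod_{l\le j}\tau_l(w)$.

By Lemma A.1, under $\psi(b)\,db$ the vector $Db$ has bounded density and bounded support. Project $A_{w|i}Db$ onto the first $j$ left singular vectors of $A_{w|i}$. The projection has density at most $C/\prod_{l\le j}\sigma_l(A_{w|i})$. The integral is therefore at most
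$$
C\prod_{l\le j}\frac{\tau_l(w)}{\sigma_l(A_{w|i})}\qquad\text{for every }0\le j\le d.
$$
In the products defining $R_i(w)$, the factors with $\sigma_l(A_{w|i})<\varepsilon$ come last and are at least one. Dropping them proves (A.9).

*Step 2: all false words.* Let $\mathcal B_\ell(t)$ be the set of histories $s$ for which there are a word $w$ of length $n\le\ell^2$ and an index $i<n$ such that:

- $w$ first disagrees with $s$ at position $i+1$;
- $R_i(w)\le4^de^{-\sqrt\ell}q(w_{i+1},\dots,w_n)$;
- $\operatorname{dist}(\pi(s),f_w(\mathcal X))\le t\varepsilon$.

The weights $q$ sum to one over words of each length. By (A.9), for every $s$,
$$
\int1\{s\in\mathcal B_\ell(3)\}\,\psi(b)\,db\le C\ell^4e^{-\sqrt\ell}.
$$
View $q$ as a measure on histories and integrate over $s$. Markov's inequality and the Borel–Cantelli lemma give $q(\mathcal B_\ell(3))=O(e^{-\sqrt\ell/2})$ for almost every $b$.

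For large $\ell$, any history that shares its first $\ell^2$ entries with a member of $\mathcal B_\ell(2)$ belongs to $\mathcal B_\ell(3)$. Hence (A.1) gives, for every $\theta$,
$$
\Pr\nolimits_\theta(\mathcal B_\ell(2))\le C_\theta\,\ell^{2\dim\Theta}e^{-\sqrt\ell/2}\to0 .
$$

*Step 3: sampling error.* For $\hat P$ near $P$, telescoping bounds both $\|\hat A_w-A_w\|$ and $\sup_{\mathcal X}|\hat f_w-f_w|$ by $C\|\hat P-P\|$, uniformly in $w$. Since $\sqrt N\varepsilon\to\infty$, these quantities and $|\hat x-x_0|$ are at most $\varepsilon/2$ with probability tending to one.

On that event, every true prefix fits, and every fitting word has $\operatorname{dist}(x_0,f_w(\mathcal X))\le2\varepsilon$. The estimated ratios $R_i$ are within a factor $4^d$ of the true ones. An incorrect report thus implies $s\in\mathcal B_\ell(2)$.

*Step 4: length of the report.* Suppose $\kappa>0$. Put $n=\lfloor\ell/\chi_{J+1}\rfloor\sim\kappa\log N$. For $l\le J+1$, (A.2) gives $\log\tau_l(s|i)=-i\chi_l+o(n)$ uniformly in $i\le n$. Together with (A.1), this yields
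$$
\log R_i(s|n)\le-(n-i)\Lambda_{J+1}+o(n),\qquad\log q(s_{i+1},\dots,s_n)\ge-(n-i)h+o(n).
$$
Since $\Lambda_{J+1}>h$, condition (3) holds for all $i\le(1-\delta/2)n$ with probability tending to one. It does so even with an extra factor $4^d$ on the left. ∎

**Proof of Lemma A.3.** The event $\mathcal E$ increases with $\gamma$, so it suffices to treat rational $\gamma$. Put $L=\lceil\beta r'\rceil$. Truncating both laws at $n+L$ costs at most $Ce^{-r}$.

*Step 1: a finite grid.* Round the coordinates of $\vartheta$ to multiples of $r^{-7}$, and call the result $\vartheta'$. Transition probabilities change by factors $1+O(r^{-6})$. So do stationary probabilities, since the Markov chain tree formula expresses them as ratios of polynomials with nonnegative coefficients. As $n+L=O(r^2)$, word probabilities change by factors $1+O(r^{-4})$. We may therefore work under $\vartheta'$ at a cost $O(r^{-4})$.

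Call a word of length $n+L$ *good* if $G^{\vartheta'}_{n,i}\le2e^{-\gamma r}$ for all $\alpha r\le i\le L$. For large $r$, the remaining words lie in $\mathcal E$. They contribute at most $2\Pr_\vartheta(\mathcal E)+O(r^{-4})$ to the distance.

*Step 2: a second moment.* Fix a word $u$ of length $n$. For a good extension $w$ of $u$, put $c(w)=p_{\vartheta'}(w)/p_{\vartheta'}(u)$. For an intermediate word $v$, let $c[v]$ be the total weight of its good extensions. Goodness implies
$$
c[v]\le2e^{-\gamma r}V(v)/V(u)\qquad\text{if }|v|-n\ge\alpha r.\tag{A.10}
$$

Let $K_r$ be the density of $e^{-r}A_u\xi+\varepsilon\xi'$. Put $H=K_r-K_{r'}$ and
$$
F_u=\sum_{w\text{ good}}c(w)\,H(\cdot-\pi(w^*)).
$$
Neither $H$ nor the weights depend on $b$. The support of $F_u$ has volume at most $CV(u)$. By Cauchy–Schwarz and Plancherel,
$$
\int\|F_u\|_1^2\,\psi\,db\le CV(u)\sum_{w,w'}c(w)c(w')\,Q(w,w'),\tag{A.11}
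$$
where
$$
Q(w,w')=\int|\hat H(\zeta)|^2\,\Big|\int e^{\mathrm i\zeta'\{\pi(w^*)-\pi(w'^*)\}}\psi(b)\,db\Big|\,d\zeta .
$$

Let $w\ne w'$ have longest common prefix $v$, with $|v|=n+i$. By Lemma A.1 and the smoothness of $\psi$, the inner integral is at most $C(1+|A_v'\zeta|)^{-d-3}$ in absolute value. Also,
$$
|\hat H(\zeta)|\le C\min\{1,e^{-r}|A_u'\zeta|\}(1+\varepsilon|\zeta|)^{-d-1},\qquad|A_u'\zeta|\le e^{\Gamma i}|A_v'\zeta| .
$$
Thus (A.4) gives
$$
Q(w,w')\le C\min\{1,e^{2(\Gamma i-r)}\}/V(v).
$$

There are three kinds of terms in (A.11).

- If $i<\alpha r$, use $V(u)/V(v)\le e^{d\Gamma i}$. Then $V(u)Q(w,w')\le Ce^{-r}$, and these pairs contribute at most $Ce^{-r}$ in total.
- For each $i\ge\alpha r$, the contribution is at most $C\sum_vc[v]^2V(u)/V(v)\le Ce^{-\gamma r}$, by (A.10).
- If $w=w'$, note that $\sigma_l(A_w)\le Ce^{-r'}\sigma_l(A_u)$. By (A.4), $Q(w,w)\le C\|H\|_2^2\le C/V(w)$. Since $L\ge\alpha r$, (A.10) bounds the total by $Ce^{-\gamma r}$.

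Hence (A.11) is at most $C(e^{-r}+r^2e^{-\gamma r})$.

*Step 3: almost every $b$.* The good words contribute $\sum_up_{\vartheta'}(u)\|F_u\|_1$ to the distance. Its integral against $\psi$ is exponentially small in $r$. There are only polynomially many choices of $(n,\ell,r',\vartheta')$. By Markov's inequality and Borel–Cantelli, for almost every $b$ all these contributions are eventually below $r^{-3}$. Adding the errors proves the lemma. ∎

**Proof of Lemma A.4.** Given $s_1=S_0$, the future aggregate states are independent of the rest of the history. Replacing $X_\infty$ by $X_r$ in the simulation therefore costs at most $\|\nu_r^\vartheta-\nu_\infty^\vartheta\|_1$.

(a) The coordinates of $x_0$, including that of state $0$, are bounded away from zero. Also $|X_\infty-x_0|\le\varepsilon$. By the Hellinger bound for product measures, drawing the initial states with $X_\infty$ in place of $x_0$ costs at most $C\sqrt N\varepsilon\to0$.

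Take $r'=2\ell$. Shifting $\xi'$ shows that $\|\nu^\vartheta_{r'}-\nu^\vartheta_\infty\|_1\le Ce^{-\ell}$. Now apply Lemma A.3 with $\gamma=\alpha(h-\Lambda_J)/2$. By (A.3), $\Pr_\theta(\mathcal E)\to0$. The event depends on $O(\ell)$ aggregate states, whose likelihood ratio has bounded second moment by the factorization used for (A.6). Hence $\Pr_\vartheta(\mathcal E)\to0$ as well.

(b) Here $X_\infty=x_0$ and $V(w)=|\det A_w|$. So $\log G^\vartheta_{n,i}$ is a sum of $i$ bounded functions of successive transitions of a finite Markov chain. Under $\vartheta$, each term has mean $\Lambda_d(\vartheta)-h(\vartheta)$. This mean is continuous in $\vartheta$, because $\Lambda_d(\vartheta)=-\mathbb E_\vartheta\log|\det A_{S_0}|$. It is thus at most $-c_0<0$ on a compact neighborhood of $\theta$.

Take $\gamma=\alpha c_0/2$. The Poisson equation writes the centered sum as a martingale with bounded increments plus a bounded remainder, uniformly on this neighborhood. Azuma's inequality, summed over $i\ge\alpha r$, gives $\Pr_\vartheta(\mathcal E)\le Ce^{-cr}$. Lemma A.3 with $r'=r+1$ then yields
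$$
\|\nu^\vartheta_r-\nu^\vartheta_{r+1}\|_1\le Cr^{-2}\qquad\text{whenever }n\le r^2 .
$$
The sequence $\nu_r^\vartheta$ is therefore Cauchy in $L^1$. It converges weakly to $\nu_\infty^\vartheta$, so $\|\nu_r^\vartheta-\nu_\infty^\vartheta\|_1\le C/r$.

In both cases, truncation adds at most $Ce^{-r}$. ∎

## Appendix B. Gaussian results

### B.1 Notation

Notation in this appendix is independent of Appendix A. We condition on the $\rho_i$. The panel is in one-to-one correspondence with the variables
$$
y_{it}-\rho_iy_{i,t-1}=Z_t+u_{it},\qquad
\sqrt{1-\rho_i^2}\,y_{i0}=\sqrt{1-\rho_i^2}\sum_{j\ge0}\rho_i^jZ_{-j}+\tilde u_i ,
$$
for $1\le t\le T$. All the errors are independent standard normal.

Identify the coordinate $Z_{T-j}$ with $z^j$ in the Hardy space $H^2$ of the unit disc. Let $\mathcal T_f$ be the Toeplitz operator with symbol $f$, and put $\Sigma=\mathcal T_{f_\theta}$. The transformed data have covariance $C_\theta=I+\mathbf B\Sigma\mathbf B^*$ for a finite-rank operator $\mathbf B$. Splitting off the first $T$ coordinates,
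$$
G:=\mathbf B^*\mathbf B=NI_T\oplus N\Omega,\qquad
\langle\Omega\varphi,\varphi\rangle=\int|\varphi|^2d\nu,\qquad\nu=\frac1N\sum_i(1-\rho_i^2)\delta_{\rho_i}.
$$
Put $F=G(I+G)^{-1}$.

Set $B_0=1$. Recursively, let $a_j\in E$ maximize $|B_{j-1}|$ on $E$, and put
$$
B_j(z)=B_{j-1}(z)\frac{z-a_j}{1-a_jz},\qquad e_j(z)=B_{j-1}(z)\frac{\sqrt{1-a_j^2}}{1-a_jz}.
$$
The functions $e_1,\dots,e_n$ form an orthonormal basis of $H^2\ominus B_nH^2$. Since the $a_j$ accumulate inside the disc, the whole sequence is a basis of $H^2$.

Let $n_N=\lfloor\log N/(2\chi)\rfloor$. Let $\Pi$ be the orthogonal projection onto $H^2\ominus z^TB_{n_N}H^2$, which has rank $T+n_N$. Write $\|\cdot\|_E$ for the supremum on $E$. Write $X\approx Y$ if the Hilbert–Schmidt norm $\|X-Y\|_{HS}$ is $o_p(\sqrt M)$.

### B.2 Lemmas

**Lemma B.1.** The empirical measure of $a_1,\dots,a_n$ converges weakly to $\mu$, and $e^{-n\chi}\le\|B_n\|_E\le e^{-n\chi+o(n)}$.

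**Lemma B.2.** $F^{1/2}\approx\Pi$.

**Lemma B.3.** For continuous symbols $f,f'$, we have $\Pi\mathcal T_f\Pi\mathcal T_{f'}\Pi\approx\Pi\mathcal T_{ff'}\Pi$.

### B.3 Proof of Theorem 4

Write $f=f_\theta$ and $f_a=\partial f/\partial\theta_a$. The Gaussian information matrix has entries $\frac12\operatorname{tr}(W\mathcal T_{f_a}W\mathcal T_{f_b})$, where $W=\mathbf B^*C_\theta^{-1}\mathbf B$. The polar decomposition of $\mathbf B$ and the identity $G=F(I-F)^{-1}$ give
$$
W=F^{1/2}\big(I-F+F^{1/2}\Sigma F^{1/2}\big)^{-1}F^{1/2}.
$$
The operator being inverted is bounded below by $\min\{1,\inf f\}$. By Lemma B.2 and the resolvent identity,
$$
W\approx W_0:=\Pi(I-\Pi+\Pi\Sigma\Pi)^{-1}\Pi .
$$
Since $W_0\Pi\Sigma\Pi=\Pi$, Lemma B.3 gives $W_0\approx\Pi\mathcal T_{1/f}\Pi$. Further applications of Lemma B.3, with Cauchy–Schwarz for the trace, yield
$$
\operatorname{tr}(W\mathcal T_{f_a}W\mathcal T_{f_b})=\operatorname{tr}(\Pi\mathcal T_{f_af_b/f^2}\Pi)+o_p(M).
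$$
Evaluate the last trace in the basis $1,\dots,z^{T-1},z^Te_1,\dots,z^Te_{n_N}$. It equals
$$
\frac1{2\pi}\int_{-\pi}^\pi\frac{f_af_b}{f^2}\Big\{T+\sum_{j\le n_N}\frac{1-a_j^2}{|1-a_je^{\mathrm i\omega}|^2}\Big\}\,d\omega .
$$
Lemma B.1 now gives (7).

For local asymptotic normality, let $\vartheta=\theta+\eta/\sqrt M$. Let $\delta_j$ be the eigenvalues of
$$
\Delta=C_\theta^{-1/2}(C_\vartheta-C_\theta)C_\theta^{-1/2}.
$$
Then $\max_j|\delta_j|\le\sup|f_\vartheta-f|/f=O(M^{-1/2})$. Since $\|W\|_{HS}^2=O_p(M)$, replacing $f_\vartheta-f$ by $\eta'\nabla f/\sqrt M$ changes $\Delta$ by $o_p(1)$ in Hilbert–Schmidt norm. Hence $\sum_j\delta_j^2\to_p2\eta'\mathcal I_\infty\eta$.

With independent standard normal $\xi_j$, the log likelihood ratio is
$$
\frac12\sum_j\Big\{\frac{\delta_j\xi_j^2}{1+\delta_j}-\log(1+\delta_j)\Big\}
=\frac12\sum_j\delta_j(\xi_j^2-1)-\frac14\sum_j\delta_j^2+o_p(1).
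$$
The first term on the right differs by $o_p(1)$ from $M^{-1/2}\eta'$ times the score. By Lyapunov's theorem, it converges in law to $\mathcal N(0,\eta'\mathcal I_\infty\eta)$. ∎

### B.4 Proofs of the lemmas

**Proof of Lemma B.1.** By (6), $\int\log|B_n|\,d\mu=-n\chi$, which gives the lower bound. The choice of the $a_j$ then implies
$$
\sum_{i<j\le n}g(a_i,a_j)=-\sum_{j\le n}\log\|B_{j-1}\|_E\le\chi\,\frac{n(n-1)}2 .
$$
Truncating $g$ and passing to the limit shows that every weak limit of the empirical measures has energy at most $\chi$. It therefore equals $\mu$.

If $x_n\to x$ in $E$ along a subsequence, lower semicontinuity of $g$ and (6) give $\liminf n^{-1}\sum_{j\le n}g(x_n,a_j)\ge\chi$ along that subsequence. Taking $x_n$ to maximize $|B_n|$ proves the upper bound. ∎

**Proof of Lemma B.2.** *Step 1: a sampling inequality.* A function $\varphi\in\operatorname{span}(e_1,\dots,e_n)$ is rational, with at most simple poles at $1/a_1,\dots,1/a_n$ on the Riemann sphere. These points stay away from $E$. Near $E$, the Green functions of the complement of $E$ with these poles are at most $C\sqrt{\operatorname{dist}(z,E)}$.

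The maximum principle bounds $\log(|\varphi|/\|\varphi\|_E)$ by the sum of these Green functions. So $|\varphi|\le C\|\varphi\|_E$ within distance $cn^{-2}$ of $E$, and Cauchy's estimate gives $\|\varphi'\|_E\le Cn^2\|\varphi\|_E$. It follows that $|\varphi|\ge\|\varphi\|_E/2$ on a subinterval of $E$ of length $cn^{-2}$.

The empirical distribution function of the $\rho_i$ has uniform error $O_p(N^{-1/2})$. Hence, for any fixed $C_0$, with probability tending to one,
$$
\int|\varphi|^2d\nu\ge cn^{-2}\|\varphi\|_E^2\tag{B.1}
$$
for all $n\le C_0\log N$ and all such $\varphi$.

*Step 2: a determinant.* Let $\Omega_n=(\int e_ie_j\,d\nu)_{i,j\le n}$. By the Cauchy–Binet formula,
$$
\det\Omega_n=\frac1{n!}\int\det[e_j(x_i)]^2\,d\nu(x_1)\cdots d\nu(x_n).
$$
At $x_i=a_i$ the matrix is triangular. Its diagonal entries have absolute value at least $\|B_{j-1}\|_E\ge e^{-(j-1)\chi}$. Applying (B.1) to each variable in turn gives
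$$
\log\det\Omega_n\ge-\chi n^2-O(n\log n).
$$

Let $\Phi(t)=\log\det(I+e^t\Omega)$, and take $t=c_1\log N$ for a fixed $c_1>0$. Compressing to the first $n=\lfloor t/(2\chi)\rfloor$ coordinates gives
$$
\Phi(t)\ge nt+\log\det\Omega_n\ge t^2/(4\chi)-o_p(t^2).
$$
Hadamard's inequality and Lemma B.1 give
$$
\Phi(t)\le\sum_j\log(1+e^t\|e_j\|_E^2)\le t^2/(4\chi)+o(t^2).
$$
The function $\Phi$ is convex. Taking difference quotients with $c_1$ on either side of one yields
$$
\operatorname{tr}\{N\Omega(I+N\Omega)^{-1}\}=\Phi'(\log N)=n_N+o_p(\log N).
$$
Thus $\operatorname{tr}F=M+o_p(M)$.

*Step 3: the subspace.* By Lemma B.1,
$$
\operatorname{tr}\{(I-\Pi)F\}\le\sum_{j>n_N}\min\{1,N\|e_j\|_E^2\}=o(\log N).
$$
So $\operatorname{tr}(\Pi F)=M+o_p(M)$. Since $F^{1/2}\ge F$,
$$
\|F^{1/2}-\Pi\|_{HS}^2\le\operatorname{tr}F+\operatorname{tr}\Pi-2\operatorname{tr}(\Pi F)=o_p(M).\qquad∎
$$

**Proof of Lemma B.3.** Let $S$ be multiplication by $z$, and let $U$ be multiplication by $z^TB_{n_N}$. Then $\Pi=I-UU^*$ and $SU=US$. We have $S^*(U^*S-SU^*)=0$, and the kernel of $S^*$ is one-dimensional. So the commutator of $\Pi$ and $S$ has rank at most one.

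Suppose first that $f$ and $f'$ are trigonometric polynomials. Then both $\Pi\mathcal T_f-\mathcal T_f\Pi$ and $\mathcal T_f\mathcal T_{f'}-\mathcal T_{ff'}$ have rank and norm bounded independently of $N$ and $T$. The difference in the lemma therefore has bounded Hilbert–Schmidt norm.

For continuous symbols, uniform approximation within $\delta$ adds at most $C\delta\|\Pi\|_{HS}\le C\delta\sqrt M$. Letting $\delta\to0$ completes the proof. ∎
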